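\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tht}{\theta}
\newcommand{\pa}{\partial}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title[All Generalized SQG Equations on the Half-Plane]
{Local Regularity and Finite Time Singularity \\ for All Generalized SQG Equations on the Half-Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generalized SQG equation on the half-plane is locally well-posed for every $\alpha\in(0,\frac12)$, in a class containing all compactly supported data that are smooth up to the boundary. We also prove that for every such $\alpha$, some of these data lead to finite time blow-up. Both results were previously known only for $\alpha\le\frac14$, beyond which the equation is ill-posed in the weighted Lipschitz spaces used to obtain them. The blow-up persists under uniformly small odd perturbations of the data, and every odd renormalized continuation of the solution becomes discontinuous in finite time.
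\end{abstract}

\maketitle

\section{Introduction and Main Results} \label{S1}

The generalized SQG (g-SQG) equation with parameter $\alpha\in(0,\frac12)$ is the transport PDE
\begin{equation}\label{1.1}
\pa_t\tht+u\cdot\nabla\tht=0
\end{equation}
whose velocity is a multiple of $\nabla^\perp(-\Delta)^{-1+\alpha}\tht$. The endpoints $\alpha=0$ and $\alpha=\frac12$ are the 2D Euler and SQG equations. We consider it on the half-plane $D:=\bbR\times\bbR^+$ with the Dirichlet Laplacian, so after a rescaling of time we have
\begin{equation}\label{1.2}
u=K*\tht,\qquad K(y):=\frac{(y_2,-y_1)}{|y|^{2+2\alpha}}.
\end{equation}
Here and in all convolutions below, functions on $D$ are extended to $\bbR^2$ oddly in $x_2$. We write $\pa_j:=\pa_{x_j}$ and $D^+:=\bbR^+\times\bbR^+$.

Singularity formation on $D$ was first proved for patch solutions with $\alpha<\frac1{24}$ by Kiselev, Ryzhik, Yao, and Zlato\v s \cite{KRYZ,KYZ}, and then for $\alpha<\frac16$ by Gancedo and Patel \cite{GanPat} (see also \cite{MTXX,JeoZla}). The corresponding theory for \eqref{1.1} uses the spaces $X_\beta$ of all $\tht\in L^1(D)\cap L^\infty(D)$ for which $\pa_1\tht$ and $\min\{x_2^\beta,1\}\pa_2\tht$ are bounded. Zlato\v s \cite{Zla} and, independently, Jeong, Kim, and Yao \cite{JKY} proved local well-posedness in such spaces when $\alpha\le\frac14$ and $\beta\in[2\alpha,1-2\alpha]$. Blow-up from smooth data for these $\alpha$ was obtained in \cite{Zla}.

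Both parts of this theory stop at or very near $\alpha=\frac14$. For larger $\alpha$ the PDE is ill-posed in every $X_\beta$ \cite{Zla}, and smooth data that do not vanish on $\pa D$ admit no solutions in $C^{2\alpha}$ \cite{JKY}. The velocity estimates behind the blow-up proof in \cite{Zla} fail at $\alpha\approx0.257$. To the best of our knowledge, neither local well-posedness for such data nor blow-up on $D$ has been established for any $\alpha\in(\frac14,\frac12)$. Related results in other settings include well-posedness of SQG for data vanishing on the boundary \cite{ConNgu,JKM}, self-similar blow-up for a one-dimensional model of the boundary dynamic \cite{HQSW}, and Silvestre's recent blow-up result for SQG on the torus (which we know of through \cite{BXX}).

The obstruction at $\alpha=\frac14$ does not disappear if one merely asks for more derivatives. When $\tht$ does not vanish on $\pa D$, it generates a shear $\pa_2u_1\approx c_\alpha\tht x_2^{-2\alpha}$, and $\pa_2\tht$ typically acquires the same growth. The equation for $\pa_1^k\tht$ contains the term $\pa_2\tht\,\pa_1^ku_2$, and a bound on $\pa_1^k\tht$ only gives $\pa_1^ku_2=O(x_2^{1-2\alpha})$. The resulting bound $x_2^{1-4\alpha}$ is useless for $\alpha>\frac14$, whatever $k$ is.

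We show here that the shear that causes this difficulty also resolves it. The derivative $\pa_2\tht$ is only large where the shear is comparably strong, and there the shear makes the above term small on average in time. To exploit this, we use a class of functions that records the first of these facts. Let $Z_1:=\pa_1$ and $Z_2:=x_2\pa_2$, let $Z^\kappa:=Z_1^{\kappa_1}Z_2^{\kappa_2}$, and define
\[
\|\tht\|_{k,p}:=\sum_{|\kappa|\le k}\|Z^\kappa\tht\|_{L^p(D)}
\qquad\text{and}\qquad
[\tht]:=\sup_{x\in D}\frac{|\pa_2\tht(x)|}{1+|\tht(x)|x_2^{-2\alpha}}.
\]
Let $Y$ be the set of all $\tht\in C^\infty(D)$ that are supported in some box $B_R:=[-R,R]\times(0,R]$, and for which $[\tht]$ and all the norms $\|\tht\|_{k,\infty}$ are finite. Then $C_c^\infty(\overline D)\subseteq Y\subseteq X_{2\alpha}$. We call a smooth solution on $[0,T)\times D$ \emph{regular} if its support, $[\tht(t,\cdot)]$, and each $\|\tht(t,\cdot)\|_{k,\infty}$ stay bounded on compact subintervals of $[0,T)$.

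\begin{theorem}\label{T.1.1}
Let $\alpha\in(0,\frac12)$, and let $m_\alpha$ be the smallest integer greater than $2+\frac1{1-2\alpha}$.

(i) Each $\tht_0\in Y$ gives rise to a unique regular solution $\tht$ to \eqref{1.1}--\eqref{1.2} on a maximal interval $[0,T_{\tht_0})$. If $\tht_0$ is supported in $B_R$, then $T_{\tht_0}$ has a positive lower bound that only depends on $\alpha$ and on upper bounds for $R$, $[\tht_0]$, and $\|\tht_0\|_{m_\alpha,\infty}$. If $T_{\tht_0}<\infty$, then
\[
\limsup_{t\to T_{\tht_0}}\|\pa_1^2\tht(t,\cdot)\|_{L^\infty}=\infty.
\]
Moreover, let $T<T_{\tht_0}$ and let $\tht'$ be any locally Lipschitz solution on $[0,T]\times D$ whose support and $\|\tht'(t,\cdot)\|_{2,\infty}$ stay bounded. Then
\begin{equation}\label{1.3}
\sup_{t\in[0,T]}\|\tht'(t,\cdot)-\tht(t,\cdot)\|_{L^2}\le C\|\tht'(0,\cdot)-\tht_0\|_{L^2},
\end{equation}
with $C$ depending only on $\alpha,\tht,T$, and these two bounds.

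(ii) There are $\delta,\eps_0,C_0>0$, depending only on $\alpha$, such that the following holds. If $\eps\in(0,\eps_0]$, and $\tht_0\in Y$ is odd in $x_1$ and satisfies
\begin{equation}\label{1.4}
-\delta\le\tht_0\le1+\delta\ \text{ on }D^+\qquad\text{and}\qquad\tht_0\ge1-\delta\ \text{ on }(\eps,2)\times(0,2),
\end{equation}
then $T_{\tht_0}\le T_\eps:=C_0\eps^{2\alpha}$. In particular, some $\tht_0\in C_c^\infty(\overline D)$ lead to finite time blow-up.
\end{theorem}

{\it Remarks.}
1. This covers the whole g-SQG range. When $\alpha\ge\frac12$, smooth data that do not vanish on $\pa D$ have unbounded velocities.
\smallskip

2. Regular solutions take values in $X_{2\alpha}\subseteq C^{1-2\alpha}$, so there is no conflict with the non-existence result in \cite{JKY}. The data that yield ill-posedness in \cite{Zla} do not belong to $Y$.
\smallskip

3. We require more regularity than \cite{Zla,JKY} do for $\alpha\le\frac14$, and our blow-up criterion involves two tangential derivatives rather than one. We do not prove that $\pa_1\tht$ is already unbounded as $t\to T_{\tht_0}$.
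\smallskip

Our second result shows that the breakdown in Theorem \ref{T.1.1}(ii) cannot be avoided by passing to a larger class of odd solutions. Let $\tht$ be measurable, with $\tht(t,\cdot)$ bounded in $L^1(D)\cap L^\infty(D)$ for $t\in[0,T]$. We call it a \emph{renormalized solution} if
\begin{equation}\label{1.5}
\int_D\Gamma(\tht)\phi\,dx\,\Big|_{0}^{t}=\int_0^t\int_D\Gamma(\tht)\,(\pa_s\phi+u\cdot\nabla\phi)\,dx\,ds
\end{equation}
for all $t\in[0,T]$, all $\Gamma\in C(\bbR)$, and all compactly supported Lipschitz $\phi$ on $[0,T]\times\overline D$. Any solution transported by a measure-preserving flow of $u$ is renormalized. This includes regular solutions, as well as classical solutions in $L^\infty([0,T];X_\beta)$ with any $\beta\in[0,1)$, whose velocities are locally Lipschitz with $|u_2|\le Cx_2$ \cite[Section 2]{Zla}.

\begin{theorem}\label{T.1.2}
For each $\alpha\in(0,\frac12)$, the constants in Theorem \ref{T.1.1}(ii) can be chosen so that the following holds for all $\eps\in(0,\eps_0]$. Let $\tht$ be a renormalized solution on $[0,T]$, with $T\le T_\eps$, that is odd in $x_1$ and whose initial datum satisfies \eqref{1.4}. Then
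\begin{equation}\label{1.6}
\frac1{R^2}\int_{(0,R)^2}\tht(t,x)\,dx\ge\frac12
\end{equation}
for all $t\in[0,T]$ and $R\in(0,1]$ with $R\ge\ell(t):=[\frac\alpha8(T_\eps-t)]^{1/2\alpha}$. Hence $\|\pa_1\tht(t,\cdot)\|_{L^\infty}\ge\ell(t)^{-1}$, and if $T=T_\eps$, then $\tht(T_\eps,\cdot)$ is discontinuous at the origin.
\end{theorem}

This also applies to odd pairs of patches whose characteristic functions solve \eqref{1.1} weakly. It shows that for any $\alpha\in(0,\frac12)$, two such patches with data as in \eqref{1.4} cannot stay apart until time $T_\eps$.

Let us describe the proofs and their sources. Theorem \ref{T.1.1}(i) rests on an $L^2$ estimate without loss of derivatives for the linearized equation, Lemma \ref{L.2.3}. We split the problematic term into products of operators that are smooth with respect to the flow in the sense of Kato \cite{Kato}. Their smoothness is a form of velocity averaging \cite{GLPS}, with $x_2$ in the role of the velocity. A loss of derivatives was overcome in a related way by Han-Kwan and Rousset \cite{HKR} for Vlasov equations. The norms $\|\cdot\|_{k,p}$ are the usual conormal ones (see, e.g., \cite{MasRou}), and the leading term of the shear was identified in \cite[Lemma 2.1]{JKY}.

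The geometry in Theorem \ref{T.1.2} is that of \cite{KS,KRYZ,Zla}. The last two papers construct a moving barrier that withstands the worst possible arrangement of $\tht$ on its far side, and this restricts $\alpha$. We instead show that such arrangements never occur, because $\tht$ stays close on average to the Bahouri--Chemin state $\sgn(x_1x_2)$ \cite{BahChe} at all scales between $\ell(t)$ and $1$. We do this by following localized first moments of $1-\tht$. The symmetrization and the sign property that control them are those used by Iftimie, Sideris, and Gamblin \cite{ISG} for the center of vorticity of odd-odd Euler flows.

\bigskip\noindent
{\bf Organization of the Paper.}
Section \ref{S2} derives Theorem \ref{T.1.1}(i) from Lemma \ref{L.2.3}, which is proved in Section \ref{S3}. Section \ref{S4} contains the proofs of Theorems \ref{T.1.2} and \ref{T.1.1}(ii), and can be read on its own. Throughout, we let $\gamma:=1-2\alpha\in(0,1)$.

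\section{Proof of Theorem \ref{T.1.1}(i)} \label{S2}

Fix $0\le j\in C_c^\infty((-1,1))$ with integral $1$, and let $J_sf(x):=\int f(x_1-s\tau,x_2)j(\tau)\,d\tau$. We will obtain estimates that are uniform in $\nu\in[0,1]$ for the equation
\begin{equation}\label{2.1}
\pa_t\tht+u\cdot\nabla\tht=0,\qquad u:=J_\nu^2v,\qquad v:=K*\tht,
\end{equation}
which is \eqref{1.1}--\eqref{1.2} when $\nu=0$. Note that $u$ is divergence-free, $u_1$ is even in $x_2$, and $u_2$ is odd in $x_2$. We denote
\[
U:=\Big(u_1,\frac{u_2}{x_2}\Big),\qquad \cD:=\pa_t+u\cdot\nabla=\pa_t+U\cdot Z,\qquad\lambda:=|\tht|+\nu,\qquad\sigma:=1+\lambda x_2^{-2\alpha}.
\]
Regular solutions to \eqref{2.1} are defined as before, with $\|\sigma^{-1}\pa_2\tht\|_{L^\infty}$ in place of $[\tht]$. Time is fixed in the first two lemmas.

\begin{lemma}\label{L.2.1}
Let $\tht$ be supported in $B_R$, with $\|\tht\|_{k+1,\infty}<\infty$. If $|\kappa|=k$ and $p\in[2,\infty]$, then
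\begin{align}
\|Z^\kappa v\|_{L^p}+\|Z^\kappa u\|_{L^p}&\le C\|\tht\|_{k,p},\label{2.2}\\
\|Z_1^kU_2\|_{L^p}\le2\|Z_1^{k+1}u_1\|_{L^p}&\le C\|Z_1^{k+1}\tht\|_{L^p},\label{2.3}\\
\|Z^\kappa U_2\|_{L^p}&\le C\|\tht\|_{k,p}\qquad\ \ \text{if }\kappa_2\ge1,\label{2.4}\\
\|Z^\kappa U\|_{L^\infty}&\le C\|\tht\|_{k+1,p}\qquad\text{if }p>2/\gamma,\label{2.5}
\end{align}
with $C$ depending only on $\alpha,R,k,p$.
\end{lemma}

\begin{proof}
Let $H$ be homogeneous of degree $\gamma-2$ and smooth away from the origin. It is in $L^1$ near the origin and in $L^2\cap L^\infty$ away from it, so $\|H*f\|_{L^p}\le C\|f\|_{L^p}$ for $f$ supported in $B_R$. H\"older's inequality also gives $\|H*f\|_{L^\infty}\le C\|f\|_{L^p}$ when $p>2/\gamma$. Clearly $Z_1$ commutes with the convolution. Applying $\pa_2$ to $x_2(H*f)=H*(y_2f)+(y_2H)*f$, and noting that $y_2f$ has no jump across $\pa D$, we get
\[
Z_2(H*f)=H*Z_2f+\pa_2(y_2H)*f.
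\]
The kernel $\pa_2(y_2H)$ is of the same type as $H$, so \eqref{2.2} follows by induction. Next,
\begin{equation}\label{2.6}
U_2(x)=-\frac1{x_2}\int_0^{x_2}Z_1u_1(x_1,s)\,ds\qquad\text{and}\qquad Z_2U_2=-Z_1u_1-U_2.
\end{equation}
The first identity and Hardy's inequality yield \eqref{2.3}. By the second, $Z^\kappa U_2$ is a linear combination of $Z_1^{\kappa_1}U_2$ and the functions $Z_1^{\kappa_1+1}Z_2^iu_1$ with $i<\kappa_2$. This gives \eqref{2.4}, and also \eqref{2.5} if we use the $L^\infty$ bound on $H*f$.
\end{proof}

\begin{lemma}\label{L.2.2}
Let $\tht\in C^1(D)$ have bounded support and satisfy $|\tht|+|\pa_1\tht|\le A_0$ and $|\pa_2\tht|\le M_1+M_2\lambda x_2^{-2\alpha}$, with $M_1,M_2\ge1$. Let $M:=M_1+M_2^{1/\gamma}$. Then for $x,y\in D$ we have
\begin{align}
|\tht(x)-\tht(y)|&\le CM|x-y|+CM_2\lambda(x)|x_2^\gamma-y_2^\gamma|,\label{2.7}\\
|\pa_2v_1(x)-c_\alpha\tht(x)x_2^{-2\alpha}|&\le CM+CM_2\lambda(x)x_2^{\alpha\gamma-2\alpha},\label{2.8}\\
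|\pa_2v_1(x)|+|\pa_2u_1(x)|&\le CM+CM_2\lambda(x)x_2^{-2\alpha},\label{2.9}
\end{align}
where $c_\alpha:=2\int_\bbR(1+s^2)^{-1-\alpha}ds$ and $C$ only depends on $\alpha$ and $A_0$.
\end{lemma}

\begin{proof}
If $|x_2^\gamma-y_2^\gamma|\ge M_2^{-1}$, then $|x-y|\ge M_2^{-1/\gamma}$ and \eqref{2.7} is trivial. Otherwise it follows from the bound on $\pa_1\tht$ and Gronwall's inequality for $g(s):=|\tht(x_1,s)-\tht(x)|$, because
\[
|g'(s)|\le M_1+M_2(\lambda(x)+g(s))s^{\gamma-1}
\]
and the integral of $M_2s^{\gamma-1}$ between $x_2$ and $y_2$ is at most $1/\gamma$.

Next, we have
\[
|x_2^\gamma-y_2^\gamma|\le\min\{|x-y|^\gamma,\,x_2^{-2\alpha}|x-y|\}\le x_2^{\alpha\gamma-2\alpha}|x-y|^{1-\alpha\gamma}.
\]
So if $|f(x)-f(y)|\le a_1|x-y|+a_2|x_2^\gamma-y_2^\gamma|$ for all $y\in D$ with $|x-y|\le1$, then
\begin{equation}\label{2.10}
\int_D\frac{|f(x)-f(y)|}{|x-y|^{3-\gamma}}\,dy\le C_\alpha\big(\|f\|_{L^\infty}+a_1+a_2x_2^{\alpha\gamma-2\alpha}\big).
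\end{equation}
The kernel $L:=\pa_2K_1$ is homogeneous of degree $\gamma-3$. Differences of translates of $K_1$ are integrable with integral $0$, so
\begin{equation}\label{2.11}
\pa_2v_1(x)=\int_{\bbR^2}L(x-y)(\tht(y)-\tht(x))\,dy.
\end{equation}
Write $\tht(y)-\tht(x)=[\tht(y)-\sgn(y_2)\tht(x)]-2\tht(x)\chi_{\{y_2<0\}}$. The last term contributes
\[
2\tht(x)\int_\bbR K_1(s,x_2)\,ds=c_\alpha\tht(x)x_2^{-2\alpha},
\]
and the bracket contributes at most a multiple of the integral in \eqref{2.10} with $f=\tht$. This proves \eqref{2.8}. The bound on $\pa_2v_1$ in \eqref{2.9} follows, using $M_2\lambda\le CM$ when $x_2\ge1$. It extends to $\pa_2u_1$ because $\lambda(x_1+s,x_2)\le(1+2A_0)\lambda(x)$ for $|s|\le2\nu$.
\end{proof}

The only estimate in \eqref{2.2}--\eqref{2.4} that loses a derivative is \eqref{2.3}. The following key lemma makes up for this, and we prove it in the next section.

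\begin{lemma}\label{L.2.3}
Let $\tht$ be a regular solution to \eqref{2.1} on $[0,T]$ that is supported in $B_R$, and let $N$ be an upper bound for $T$, $R$, $\|\tht(t,\cdot)\|_{2,\infty}$, and $\sigma^{-1}|\pa_2\tht|$. Let $F$ be locally Lipschitz on $[0,T]\times D$ and solve
\begin{equation}\label{2.12}
\cD F+\pa_2\tht\;J_\nu^2(K_2*F)=H,
\end{equation}
with $F,\pa_1F,H$ bounded and supported in $B_R$. Then for all $t\in[0,T]$ we have
\[
\|F(t,\cdot)\|_{L^2}\le C_{\alpha,N}\Big(\|F(0,\cdot)\|_{L^2}+\int_0^t\|H(s,\cdot)\|_{L^2}\,ds\Big).
\]
\end{lemma}

We will also need Gagliardo--Nirenberg inequalities for functions with bounded support. The adjoints of $Z_1$ and $Z_2$ are $-Z_1$ and $-Z_2-1$, with no boundary terms. So integration by parts in $\int|Z_if|^p$ and H\"older's inequality give
\begin{equation}\label{2.13}
\|Z_if\|_{L^p}^2\le C_p\|f\|_{L^q}\big(\|Z_i^2f\|_{L^s}+\|Z_if\|_{L^s}\big)
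\end{equation}
when $p\in[2,\infty)$ and $\frac2p=\frac1q+\frac1s$. For $m\ge3$ and $2\le k\le m$, let $p_k:=\frac{2(m-2)}{k-2}$ and $n_k:=\|f\|_{k,p_k}$. Then \eqref{2.13} yields $n_k^2\le C_mn_{k-1}n_{k+1}$ for $2<k<m$, and therefore
\begin{equation}\label{2.14}
\|f\|_{k,p_k}\le C_m\|f\|_{2,\infty}^{\frac{m-k}{m-2}}\|f\|_{m,2}^{\frac{k-2}{m-2}}.
\end{equation}

\begin{lemma}\label{L.2.4}
Let $\tht$ be a regular solution to \eqref{2.1} on $[0,T]$, with initial datum $\tht_0\in Y$ supported in $B_R$. Let $A$ be an upper bound for $T$, $R$, $[\tht_0]$, $\|\tht_0\|_{m_\alpha,\infty}$, and $\sup_{[0,T]\times D}|\pa_1^2\tht|$. Then the support of $\tht$, $\sigma^{-1}|\pa_2\tht|$, and $|\cD\pa_1^2\tht|$ are bounded in terms of $\alpha$ and $A$. Each $\|\tht(t,\cdot)\|_{k,\infty}$ is bounded in terms of $\alpha,A,k$, and $\tht_0$.
\end{lemma}

\begin{proof}
The $L^1$ and $L^\infty$ norms of $\tht$ are conserved, which bounds $u$ and hence the support. Interpolation in $x_1$ bounds $\pa_1\tht$. Then \eqref{2.3} and \eqref{2.6} bound $U_2$, $Z_1U$, and $Z_2U_2$. In particular, the flow $\Phi_t$ of $u$ is a measure-preserving diffeomorphism of $D$ that changes $x_2$ by at most a bounded factor. We have
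\begin{equation}\label{2.15}
\cD Z^\kappa\tht=-\sum_{0\ne\kappa'\le\kappa}\binom\kappa{\kappa'}Z^{\kappa'}U\cdot ZZ^{\kappa-\kappa'}\tht.
\end{equation}
So \eqref{2.2} gives $|\cD Z_2\tht|\le C(1+\|Z_2\tht\|_{L^\infty})$, which bounds $Z_2\tht$ and then $ZU$. Now \eqref{2.2} and \eqref{2.4} give $|\cD Z^\kappa\tht|\le C\|\tht\|_{2,\infty}$ when $|\kappa|=2$ and $\kappa_2\ge1$. Since $|Z_1^2\tht|\le A$, this bounds $\|\tht\|_{2,\infty}$.

Next we consider
\begin{equation}\label{2.16}
\cD\pa_2\tht=-\pa_2u_1\,\pa_1\tht+\pa_1u_1\,\pa_2\tht.
\end{equation}
Let $g(t,a):=\pa_2\tht(t,\Phi_t(a))$ and $\omega(a):=\lambda(0,a)a_2^{-2\alpha}$, and note that $\lambda$ is constant along the flow. By \eqref{2.9}, there is $C_1=C_1(\alpha,A)$ such that at any fixed time and for any $M_1,M_2\ge1$,
\[
|g|\le M_1+M_2\omega\ \text{ on }D\qquad\Longrightarrow\qquad|\pa_tg|\le C_1(M_1+M_2^{1/\gamma}+M_2\omega)\ \text{ on }D.
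\]
Let $M_1(t)$ and $M_2(t)$ solve
\[
M_2'=2C_1M_2,\qquad M_1'=2C_1(M_1+M_2^{1/\gamma}),\qquad M_1(0)=M_2(0)=1+2[\tht_0].
\]
This system is triangular, and its solution is global. The function $q(t):=\sup_D|g|/(M_1+M_2\omega)$ is continuous, because regularity of $\tht$ and the above implication show that $|\pa_tg|/(1+\omega)$ is bounded. We have $q(0)\le\frac12$. If $q\le1$ on $[0,t]$, then $|\pa_tg|\le\frac12(M_1'+M_2'\omega)$ there, and so $q(t)\le\frac12$. Thus $q\le\frac12$ on $[0,T]$. This bounds $\sigma^{-1}\pa_2\tht$, so Lemma \ref{L.2.3} applies with $N=N(\alpha,A)$.

Now let $m\ge3$ and $|\kappa|\le m$. By Lemma \ref{L.2.1} and \eqref{2.14}, each term in \eqref{2.15} with $i:=|\kappa'|\le m-1$ has $L^2$ norm at most
\[
C\|\tht\|_{i+1,p_{i+1}}\|\tht\|_{m-i+1,p_{m-i+1}}\le C\|\tht\|_{2,\infty}\|\tht\|_{m,2}.
\]
By \eqref{2.2} and \eqref{2.4}, so do the terms with $|\kappa'|=m$, with the single exception of
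\[
Z_1^mU_2\,Z_2\tht=\pa_2\tht\;J_\nu^2(K_2*\pa_1^m\tht).
\]
We apply Lemma \ref{L.2.3} to $F=\pa_1^m\tht$, and integrate \eqref{2.15} along the flow for all other $\kappa$. This yields
\[
\|\tht(t,\cdot)\|_{m,2}\le C\|\tht_0\|_{m,2}+C\int_0^t\|\tht(s,\cdot)\|_{m,2}\,ds,
\]
so $\|\tht(t,\cdot)\|_{m,2}\le C_{\alpha,A,m}\|\tht_0\|_{m,2}$.

When $m=m_\alpha$, we have $p_3>2/\gamma$. Hence \eqref{2.14} and \eqref{2.5} bound $Z^\kappa U$ for $|\kappa|\le2$, and then \eqref{2.15} bounds $\cD\pa_1^2\tht$. Taking larger $m$ bounds every $Z^\kappa U$ in the same way, after which \eqref{2.15} and Gronwall's inequality bound each $\|\tht\|_{k,\infty}$.
\end{proof}

\medskip\noindent
{\bf Existence.}
Let $\tht_0\in Y$ be supported in $B_R$, and first fix $\nu>0$. Since $\pa_1J_\nu$ is bounded on $L^\infty$, Lemma \ref{L.2.1} gives $\|Z^\kappa U\|_{L^\infty}\le C_{\nu}\|\tht\|_{|\kappa|,\infty}$ for every $\kappa$, including $\kappa=0$. So no derivatives are lost, and we can use Picard iteration. Let $\tht^0:=\tht_0$, and let $\tht^{n+1}$ be $\tht_0$ transported by the velocity $u^n$ of $\tht^n$. All iterates have the same $L^1$ and $L^\infty$ norms, so they are supported in a fixed box for $t\le1$.

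In the variables $(x_1,\log x_2)$, the $Z_i$ are the partial derivatives. The usual transport estimates therefore bound $\|\tht^n\|_{1,\infty}$ on a time interval determined by $\alpha,\nu,R$, and $\|\tht_0\|_{1,\infty}$. They then bound each $\|\tht^n\|_{k,\infty}$ on the same interval, because \eqref{2.15} is linear in the derivatives of order $|\kappa|\ge2$, and they show that the iterates converge uniformly. Let also $G_n(t):=\|x_2^{2\alpha}\pa_2\tht^n\|_{L^\infty}$. From \eqref{2.10} and \eqref{2.11} we get $|\pa_2u^n_1|\le C(1+G_n)x_2^{-2\alpha}$ on the box, so
\[
G_{n+1}(t)\le C+C\int_0^t(1+G_n+G_{n+1})\,ds.
\]
Hence the $G_n$ are uniformly bounded. Since $\lambda\ge\nu$, the limit is a regular solution $\tht_\nu$ to \eqref{2.1}, and it can be continued for as long as $\|\tht_\nu\|_{1,\infty}$ stays bounded.

Now let $A:=1+R+[\tht_0]+\|\tht_0\|_{m_\alpha,\infty}$, and let $C_*\ge1$ be the bound on $|\cD\pa_1^2\tht|$ from Lemma~\ref{L.2.4}. That lemma and a continuity argument show that each $\tht_\nu$ exists on $[0,\frac1{2C_*}]$, with $|\pa_1^2\tht_\nu|\le A$, and satisfies all its bounds uniformly in $\nu$. The equation then bounds all the derivatives $\pa_t^iZ^\kappa\tht_\nu$. So along some sequence $\nu\to0$, the $\tht_\nu$ converge locally uniformly on $[0,\frac1{2C_*}]\times D$ with all derivatives, and their velocities converge by dominated convergence. The limit is a regular solution to \eqref{1.1}--\eqref{1.2}.

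\bigskip\noindent
{\bf Stability, uniqueness, and continuation.}
Let $\tht'$ be as in the theorem. Then $F:=\tht'-\tht$ solves \eqref{2.12} with $\nu=0$ and
\[
H:=-(K_1*F)\,\pa_1\tht'-x_2^{-1}(K_2*F)\,Z_2F.
\]
From \eqref{2.2}, \eqref{2.3}, and \eqref{2.13} with $(p,q,s)=(4,2,\infty)$ we obtain
\[
\|H\|_{L^2}\le C\|F\|_{L^2}+C\|Z_1F\|_{L^4}\|Z_2F\|_{L^4}\le C(1+\|F\|_{2,\infty})\|F\|_{L^2}.
\]
Lemma \ref{L.2.3} and Gronwall's inequality now yield \eqref{1.3}, and hence uniqueness. Finally, assume that $T_{\tht_0}<\infty$ and $\pa_1^2\tht$ is bounded on $[0,T_{\tht_0})\times D$. Then Lemma \ref{L.2.4} bounds the support, $[\tht(t,\cdot)]$, and $\|\tht(t,\cdot)\|_{m_\alpha,\infty}$ on $[0,T_{\tht_0})$. Restarting at a time close to $T_{\tht_0}$ thus extends $\tht$ past $T_{\tht_0}$, a contradiction. This proves Theorem \ref{T.1.1}(i).

\section{Proof of Lemma \ref{L.2.3}} \label{S3}

In this section all constants, including those implicit in $\lesssim$ and $\approx$, only depend on $\alpha$ and $N$. We write $\|\cdot\|$ for the norm of $L^2(D)$ and for the corresponding operator norm. Lemmas \ref{L.2.1} and \ref{L.2.2}, together with \eqref{2.16}, give
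\begin{equation}\label{3.1}
\begin{gathered}
|\pa_1u|+|\pa_1v|+|\pa_2u_2|\lesssim1,\qquad|u_2|+|\pa_1u_2|\lesssim x_2,\\
|\pa_2u_1|+|\pa_2v_1|+|\pa_2\tht|+|\cD\pa_2\tht|\lesssim\sigma.
\end{gathered}
\end{equation}
In particular, the flow $\Phi_t$ of $u$ preserves measure and $\lambda$, and $x=\Phi_t(a)$ satisfies $x_2\approx a_2$.

We first show that the shear changes at a bounded relative rate along the flow, even where it is very strong.

\begin{lemma}\label{L.3.1}
We have $|\pa_1\cD v_1|\lesssim1$ and $|\pa_2\cD v_1|\lesssim\sigma$.
\end{lemma}

\begin{proof}
The first claim follows from $\cD v_1=U\cdot Zv_1-K_1*(U\cdot Z\tht)$ and Lemma \ref{L.2.1}. Since $\pa_2\cD v_1=\cD\pa_2v_1+\pa_2u\cdot\nabla v_1$, the second will follow from \eqref{3.1} once we show $|\cD\pa_2v_1|\lesssim\sigma$.

The odd extension of $\tht$ is transported by $u$ on both half-planes. Writing \eqref{2.11} in Lagrangian variables and differentiating in time thus gives
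\[
\cD\pa_2v_1(x)=\int_{\bbR^2}\nabla L(x-y)\cdot(u(x)-u(y))\,(\tht(y)-\tht(x))\,dy.
\]
This is justified because $u$ and $\tht$ are bounded, and Lipschitz near $x$. In the term with $\pa_2L$ we use that $u_2$ is Lipschitz on $\bbR^2$. In the term with $\pa_1L$ we integrate by parts in $y_1$ and use that $\pa_1u_1$ and $\pa_1\tht$ are bounded. We obtain
\[
|\cD\pa_2v_1(x)|\lesssim\int_{\bbR^2}\frac{|\tht(x)-\tht(y)|+|u_1(x)-u_1(y)|}{|x-y|^{3-\gamma}}\,dy.
\]
Since $\tht$ is odd and $u_1$ is even in $y_2$, the integral over the lower half-plane exceeds the one over $D$ by at most $C|\tht(x)|x_2^{-2\alpha}$. By \eqref{2.7} we have $\lambda(x_1,s)\lesssim\lambda(x)+|s-x_2|$ when $|s-x_2|\le1$. So \eqref{3.1} yields
\[
|u_1(x)-u_1(y)|\lesssim|x-y|+\lambda(x)|x_2^\gamma-y_2^\gamma|
\]
for $y\in D$ with $|x-y|\le1$. The claim now follows from \eqref{2.10} with $f=\tht$ and $f=u_1$.
\end{proof}

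\medskip\noindent
{\bf The averaging estimate.}
Let $r>0$ and $r+\nu\le\ell\le1$. We call $P\in C_c^\infty(\bbR^2)$ an \emph{$(\ell,r)$-kernel} if it is even in $y_2$, is supported in $[-3\ell,3\ell]\times[-r,r]$, and satisfies
\[
|P|+r|\pa_2P|\lesssim\frac1{\ell r}\qquad\text{and}\qquad\int_\bbR P(y_1,y_2)\,dy_1=0\quad\text{for all }y_2.
\]
The strength of the shear at these scales is measured by
\begin{equation}\label{3.2}
w(a):=\frac\ell r+\lambda(0,a)(a_2+r)^{-2\alpha},
\end{equation}
which satisfies $1\le w\lesssim r^{-1}$.

\begin{lemma}\label{L.3.2}
Let $P$ be an $(\ell,r)$-kernel and let $1\le S\lesssim r^{-1}$. Let $\mu(t,a)$ vanish unless $w(a)\approx S$, and satisfy $|\mu|+|\pa_t\mu|\lesssim1+r/a_2$. Define operators on $L^2(D)$ by
\begin{equation}\label{3.3}
A(t)\phi:=\Big(\frac{Sr}\ell\Big)^{1/2}P*\big[(\mu(t,\cdot)\phi)\circ\Phi_t^{-1}\big].
\end{equation}
There is a constant $r_1\in(0,\frac13]$ such that if $r\le r_1$, then for all $\phi\in L^2(D)$ we have
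\[
\|A(t)\|^2\lesssim r^{-1}\qquad\text{and}\qquad\int_0^T\|A(t)\phi\|^2dt\lesssim|\log r|\,\|\phi\|^2.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be the characteristic function of $[-6\ell,6\ell]\times[-2r,2r]$. We can write $P(-\,\cdot)*P=\pa_1\Psi_0$, where $\Psi_0$ is supported in this rectangle, is even in its second argument, and satisfies
\[
|\pa_2^k\Psi_0|+\ell|\pa_1\pa_2^k\Psi_0|\lesssim r^{-1-k}\qquad(k=0,1,2).
\]
Let $\Psi(x,y):=\Psi_0(x-y)-\Psi_0(x-\bar y)$, with $\bar y:=(y_1,-y_2)$, and let $\Pi:=\pa_{x_1}\Psi=-\pa_{y_1}\Psi$. Both are odd in $x_2$ and in $y_2$. So with $\tau(s):=\frac s{s+r}$, we have for $x,y\in D$,
\begin{equation}\label{3.4}
|\Psi(x,y)|+\ell|\Pi(x,y)|\lesssim r^{-1}\tau(x_2)\tau(y_2)\chi(x-y).
\end{equation}
From now on let $x=\Phi_t(a)$, $y=\Phi_t(b)$, and $\mu_{ab}:=\mu(t,a)\mu(t,b)$. Then
\begin{equation}\label{3.5}
\|A(t)\phi\|^2=\frac{Sr}\ell\iint_{D\times D}\mu_{ab}\,\Pi(x,y)\,\phi(a)\phi(b)\,da\,db
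\end{equation}
and
\begin{equation}\label{3.6}
(|\mu_{ab}|+|\pa_t\mu_{ab}|)\,\tau(x_2)\tau(y_2)\lesssim1.
\end{equation}
Since $\Phi_t$ preserves measure, Young's inequality gives $\|A(t)\|^2\lesssim Sr/\ell\lesssim r^{-1}$. This proves the first claim. It also proves the second when $S\le\Lambda\ell/r$, where $\Lambda$ is a large constant to be chosen below.

So assume that $S>\Lambda\ell/r$. If $w(a)\approx S$ and $\Lambda$ is large, then the second term dominates in \eqref{3.2}. That is, $\lambda_a:=\lambda(0,a)$ satisfies $\lambda_a(a_2+r)^{-2\alpha}\approx S$. Since $\lambda_a\lesssim1$ and $\ell\ge r$, it follows that
\begin{equation}\label{3.7}
(a_2+r)^{2\alpha}\lesssim\Lambda^{-1},\qquad r+\nu\le\ell\lesssim\lambda_ar^\gamma,\qquad a_2\ell\lesssim r,
\end{equation}
with constants independent of $\Lambda$. Fix such $a$, and any $b\in D$. The following estimates concern times at which $\chi(x-y)=1$.

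Let $W(t):=v_1(t,x)-v_1(t,y)$, and let $s$ lie between $x_2$ and $y_2$, so $s\lesssim a_2+r$. By \eqref{2.7} and \eqref{3.7}, we have $|\tht(t,x_1,s)-\tht(t,x)|+\nu\lesssim\lambda_ar^\gamma$. So if $r_1$ is small, then $\tht(t,x_1,s)$ has the sign of $\tht(t,x)$, and both $|\tht(t,x_1,s)|$ and $\lambda(t,x_1,s)$ lie in $[\frac12\lambda_a,2\lambda_a]$. Since $\lambda_as^{-2\alpha}\gtrsim S>\Lambda$, the error in \eqref{2.8} at $(x_1,s)$ is at most $C(\Lambda^{-1}+\Lambda^{-\gamma/2})\lambda_as^{-2\alpha}$. We can therefore fix $\Lambda$ so that $\pa_2v_1(t,x_1,s)$ has one sign for all these $s$, and
\[
|\pa_2v_1(t,x_1,s)|\approx\sigma(t,x_1,s)\gtrsim S.
\]
Together with $|\pa_1v_1|\lesssim1$ and Lemma \ref{L.3.1}, this gives
\begin{equation}\label{3.8}
S|x_2-y_2|+|W'|\lesssim\ell+\Big|\int_{y_2}^{x_2}\sigma(t,x_1,s)\,ds\Big|\lesssim\ell+|W|.
\end{equation}

Next, we have
\[
\frac d{dt}\Psi(x,y)=\widetilde W\,\Pi(x,y)+V,\qquad V:=u_2(t,x)\pa_{x_2}\Psi+u_2(t,y)\pa_{y_2}\Psi,
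\]
where $\widetilde W:=u_1(t,x)-u_1(t,y)$ satisfies $|\widetilde W-W|\lesssim\nu\le\ell$. We claim that
\begin{equation}\label{3.9}
|V|\lesssim r^{-1}\tau(x_2)\tau(y_2)\chi(x-y).
\end{equation}
If $x_2+y_2\le4r$, this follows from $|u_2|\lesssim x_2$, because oddness gives $|\pa_{x_2}\Psi|\lesssim r^{-3}y_2$ and $|\pa_{y_2}\Psi|\lesssim r^{-3}x_2$. Otherwise $x_2,y_2\ge r$ and $V=(u_2(t,x)-u_2(t,y))\pa_2\Psi_0(x-y)$. Then \eqref{3.9} holds because $|u_2(t,x)-u_2(t,y)|\lesssim x_2\ell+r\lesssim r$, by \eqref{3.1} and \eqref{3.7}.

Now let $\Omega:=W/(W^2+\ell^2)$. By \eqref{3.8},
\begin{equation}\label{3.10}
|\Omega|+|\Omega'|+\ell^{-1}|1-\Omega\widetilde W|\lesssim\frac1{\ell+|W|}\lesssim\frac1{\ell+S|x_2-y_2|}.
\end{equation}
At all times we have the identity
\[
\mu_{ab}\Pi=\frac d{dt}\big(\mu_{ab}\Omega\Psi\big)+\mu_{ab}(1-\Omega\widetilde W)\Pi-\mu_{ab}\Omega V-\Psi\frac d{dt}(\mu_{ab}\Omega).
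\]
By \eqref{3.4}, \eqref{3.6}, \eqref{3.9}, and \eqref{3.10}, both $\mu_{ab}\Omega\Psi$ and the last three terms are $O(h(x-y))$, where
\[
h(z):=\frac{\chi(z)}{r(\ell+S|z_2|)}\qquad\text{and}\qquad\|h\|_{L^1}\lesssim\frac\ell{Sr}\log\Big(1+\frac{2Sr}\ell\Big)\lesssim\frac\ell{Sr}|\log r|.
\]
We insert this identity into \eqref{3.5}, integrate over $[0,T]$, and apply Young's inequality at each fixed time. The second claim follows.
\end{proof}

\medskip\noindent
{\bf Decomposition of the non-local term.}
Fix a radial $0\le\eta\in C_c^\infty(\bbR^2)$ that is supported in the unit disc and has integral $1$, and let $\eta_r:=r^{-2}\eta(\cdot/r)$. By symmetry and scaling, $\int_0^\infty r^\gamma\,\eta_r*\eta_r\,dr$ is a positive multiple of $|y|^{-2\alpha}$. Hence there is $c>0$ such that
\[
K_2=c\int_0^\infty r^\gamma\,\pa_1(\eta_r*\eta_r)\,dr.
\]
For each $r$, let $\ell_n:=2^n(r+\nu)$, and let $n_r$ be the first $n\ge0$ with $\ell_n\ge1$. Let $\zeta_0:=J_\nu\eta_r$, and $\zeta_n:=J_{\ell_n}\eta_r$ for $n\ge1$. Then $|\pa_1^i\pa_2^k\zeta_n|\lesssim\ell_n^{-1-i}r^{-1-k}$ for $i,k\le1$. So for $n<n_r$, both
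\[
P_n:=\zeta_n-\zeta_{n+1}\qquad\text{and}\qquad P_n':=\ell_n\pa_1(\zeta_n+\zeta_{n+1})
\]
are $(\ell_n,r)$-kernels, and
\begin{equation}\label{3.11}
J_\nu^2\pa_1(\eta_r*\eta_r)=\sum_{n<n_r}\ell_n^{-1}P_n*P_n'+\pa_1(\zeta_{n_r}*\zeta_{n_r}).
\end{equation}

We use \eqref{3.11} for $r<r_0$, with a constant $r_0\le r_1$ to be chosen. Let $K^0$ be the part of $J_\nu^2K_2$ that comes from $r\ge r_0$ and from the last term in \eqref{3.11}. It is even in $y_2$, so $K^0*F$ vanishes on $\pa D$. Also,
\[
\|\pa_2K^0\|_{L^1}\lesssim\int_{r_0}^\infty r^{\gamma-2}dr+\int_0^{r_0}r^{\gamma-1}dr\lesssim r_0^{-2\alpha}.
\]
Since $|\pa_2\tht|\lesssim x_2^{-1}$, Hardy's inequality gives
\begin{equation}\label{3.12}
\|\pa_2\tht\,(K^0*F)\|\lesssim r_0^{-2\alpha}\|F\|.
\end{equation}

Now fix $r<r_0$ and $n<n_r$, and let $w$ be from \eqref{3.2} with $\ell=\ell_n$. The sets $E_k:=\{2^k\le w<2^{k+1}\}$ with $0\le k\lesssim|\log r|$ partition $D$, and we discard the empty ones. The value of $P_n*P_n'*F$ at $x=\Phi_t(a)$ only depends on $F$ at the points $y=\Phi_t(b)\in D$ with $|x_1-y_1|\le6\ell$ and $|x_2-y_2|\le2r$. For these we have $a_2+r\approx b_2+r$, and \eqref{2.7} gives $\lambda(0,b)\lesssim\lambda(0,a)+\ell$. As $\ell(b_2+r)^{-2\alpha}\le\ell/r$, we get $w(b)\lesssim w(a)$, and the converse holds by symmetry. Thus $a\in E_k$ implies
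\[
b\in E_k':=\{C^{-1}2^k\le w\le C2^k\}
\]
for some constant $C$.

For $i=(r,n,k)$, define two operators by \eqref{3.3}, with $S=2^k$ and $\ell=\ell_n$:
\begin{itemize}
\item $A_i(t)$, with $P=P_n(-\,\cdot)$ and $\mu(t,a)=2^{-k}\chi_{E_k}(a)\,\pa_2\tht(t,\Phi_t(a))$;
\item $B_i(t)$, with $P=P_n'$ and $\mu(t,a)=\chi_{E_k'}(a)$.
\end{itemize}
Lemma \ref{L.3.2} applies to both, by \eqref{3.1} and $\sigma(t,\Phi_t(a))\lesssim(1+r/a_2)w(a)$. Let $\int\cdot\,di$ stand for $c\int_0^{r_0}\sum_{n,k}\cdot\;r^{\gamma-1}dr$. Then $\phi(t):=F(t,\Phi_t(\cdot))$ satisfies
\begin{equation}\label{3.13}
\phi'(t)=-\int A_i(t)^*B_i(t)\phi(t)\,di+\widetilde H(t),\qquad\widetilde H:=\big(H-\pa_2\tht\,(K^0*F)\big)\circ\Phi_t.
\end{equation}
Let $L_i:=|\log r|\ge1$. There are $O(L_i^2)$ pairs $(n,k)$ for each $r$, so
\begin{equation}\label{3.14}
\int L_i^4\,di\lesssim\int_0^{r_0}r^{\gamma-1}|\log r|^6dr\to0\qquad\text{as }r_0\to0.
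\end{equation}

The integral in \eqref{3.13} converges absolutely in $L^2(D)$, uniformly in $t$. Indeed,
\[
A_i^*B_i\phi=r\chi_{E_k}\big[\pa_2\tht\;(\zeta_n*\zeta_n-\zeta_{n+1}*\zeta_{n+1})*\pa_1F\big]\circ\Phi_t,
\]
where the convolution is $O(r^{-1}x_2\|\pa_1F\|_{L^\infty})$, and $x_2\pa_2\tht$ is bounded and supported in $B_R$. In particular, $\|\phi'\|$ is bounded.

\bigskip\noindent
{\bf Conclusion.}
Fix $T'\le T$, and let $\|\cdot\|_*$ be the norm of $L^2([0,T'];L^2(D))$. Lemma \ref{L.3.2} and duality show that for any $\psi\in L^2(D)$ and any interval $I\subseteq[0,T']$,
\begin{equation}\label{3.15}
\|B_i\psi\|_*\lesssim L_i^{1/2}\|\psi\|\qquad\text{and}\qquad\Big\|\int_IA_{i}(s)^*G(s)\,ds\Big\|\lesssim L_{i}^{1/2}\|\chi_IG\|_*.
\end{equation}
We claim that for any two indices $i,i'$ we also have
\begin{equation}\label{3.16}
\Big\|B_i(t)\int_0^tA_{i'}(s)^*G(s)\,ds\Big\|_*\lesssim L_i^2L_{i'}^2\|G\|_*.
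\end{equation}
This follows from the classical Rademacher--Menshov decomposition (cf.~\cite{ChrKis}). Bisect $[0,T']$ repeatedly, $q:=\lceil L_i+L_{i'}\rceil$ times. A pair $s<t$ is either separated by one of these $q$ generations of bisections, or it lies in a single interval of length $2^{-q}T'$. The pairs first separated in a given generation form squares with disjoint projections onto either axis. By \eqref{3.15}, they contribute at most $C(L_iL_{i'})^{1/2}\|G\|_*$. By the first claim of Lemma \ref{L.3.2}, the pairs that are never separated contribute at most $C2^{-q}e^{(L_i+L_{i'})/2}\|G\|_*\le C\|G\|_*$. Adding these bounds proves \eqref{3.16}.

Now let
\[
Q:=\int L_i^2\|B_i\phi\|_*\,di\qquad\text{and}\qquad Q_0:=\|\phi(0)\|+\int_0^{T'}\|\widetilde H(t)\|\,dt.
\]
Minkowski's inequality and \eqref{3.15} give $\|B_i\phi\|_*\lesssim L_i^{1/2}(\|\phi(0)\|+\int_0^{T'}\|\phi'\|\,dt)$, so $Q<\infty$. Integrating \eqref{3.13} in time and using \eqref{3.15} and \eqref{3.16}, we obtain
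\[
\|B_i\phi\|_*\lesssim L_i^2(Q_0+Q)\qquad\text{and}\qquad\|\phi(T')\|\lesssim Q_0+Q,
\]
with constants independent of $r_0$. By \eqref{3.14}, we can fix $r_0$ so that the first estimate yields $Q\le\frac12(Q_0+Q)$. The second estimate and \eqref{3.12} then give
\[
\|F(T',\cdot)\|\lesssim\|F(0,\cdot)\|+\int_0^{T'}\big(\|H(t,\cdot)\|+\|F(t,\cdot)\|\big)dt
\]
for all $T'\le T$. Gronwall's inequality finishes the proof of Lemma \ref{L.2.3}.

\section{Proofs of Theorems \ref{T.1.2} and \ref{T.1.1}(ii)} \label{S4}

Theorem \ref{T.1.1}(ii) follows from Theorem \ref{T.1.2}. Indeed, a regular solution with an odd initial datum stays odd by uniqueness, and if $T_{\tht_0}>T_\eps$, then $\pa_1\tht$ would be bounded on $[0,T_\eps]\times D$. The last sentence of Theorem \ref{T.1.2} follows from \eqref{1.6} and oddness, so we only need to prove \eqref{1.6}. In this section $u=K*\tht$, and all constants $C$ only depend on $\alpha$.

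\bigskip\noindent
{\bf The velocity on the quadrant.}
For $f\in L^\infty(D^+)$ and $x\in D^+$, let
\[
u[f](x):=\int_{D^+}\mathcal K(x,y)f(y)\,dy,\qquad\mathcal K(x,y):=K(x-y)-K(x-\tilde y)-K(x-\bar y)+K(x+y),
\]
where $\tilde y:=(-y_1,y_2)$ and $\bar y:=(y_1,-y_2)$. Then $u=u[\tht]$ when $\tht$ is odd in $x_1$. We have $|\mathcal K(x,y)|\le C|x-y|^{\gamma-2}$. Since $\mathcal K(0,y)=0$, we also have $|\mathcal K(x,y)|\le C|x||y|^{\gamma-3}$ when $|y|\ge2|x|$. In particular,
\begin{equation}\label{4.1}
|u[f](x)|\le C\|f\|_{L^\infty}|x|^\gamma.
\end{equation}
The first component of $\mathcal K$ is $K^a-K^s$, where
\[
K^a(x,y):=\frac{x_2-y_2}{|x-y|^{2+2\alpha}}-\frac{x_2-y_2}{|x-\tilde y|^{2+2\alpha}},\qquad
K^s(x,y):=\frac{x_2+y_2}{|x-\bar y|^{2+2\alpha}}-\frac{x_2+y_2}{|x+y|^{2+2\alpha}}.
\]
These satisfy
\begin{equation}\label{4.2}
K^s\ge0,\qquad K^a(x,y)=-K^a(y,x),\qquad|K^a(x,y)|\le Cx_1|x-y|^{\gamma-3},
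\end{equation}
the last bound due to $0\le|x-\tilde y|-|x-y|\le2x_1$. Let $g(s):=s\int_{-x_1}^{x_1}(\tau^2+s^2)^{-1-\alpha}d\tau$. The integrals of $K^a$ and $K^s$ in $y_1$ are $g(x_2-y_2)$ and $g(x_2+y_2)$. Since $g$ is odd,
\[
-\int_{D^+}K^a\,dy=\int_{D^+}K^s\,dy=\int_{x_2}^\infty g(s)\,ds=\frac1\alpha\int_0^{x_1}\frac{d\tau}{(\tau^2+x_2^2)^{\alpha}}.
\]
So the velocity $u^*:=u[1]$ of the Bahouri--Chemin state satisfies
\begin{equation}\label{4.3}
\tfrac12u_1^*(x)=\int_{D^+}K^a(x,y)\,dy\le-2x_1|x|^{-2\alpha}\qquad\text{and}\qquad u_2^*(x)=-u_1^*(x_2,x_1)\ge0.
\end{equation}

\medskip\noindent
{\bf Setup.}
We will pick a large $M\ge10$ and then a small $d\in(0,10^{-4}]$, both depending only on $\alpha$, so that
\[
\eta:=M^{-2\alpha}+M^\gamma d^{\gamma/4}
\]
is as small as needed below. Note that $d\le\eta$. Let
\[
\delta:=d^2,\qquad C_0:=8\alpha^{-1}d^{-\alpha},\qquad R_0:=(4M)^{-1},\qquad h:=\sqrt d\,R_0.
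\]
Then $\ell(0)=\eps/\sqrt d$ and $\ell'=-\frac1{16}\ell^\gamma$.

The velocity $u$ is bounded and uniformly $C^\gamma$ in space, and $u_1$ vanishes on the $x_2$ axis. So if we multiply $\phi$ by $\min\{(x_1)_+/s,1\}$ and let $s\to0$, we see that \eqref{1.5} holds with $D^+$ in place of $D$. Take $\Gamma\ge0$ vanishing precisely on $[-\delta,1+\delta]$, and $\phi=(L-|x|-t\|u\|_{L^\infty})_+$ with large $L$. This shows that $-\delta\le\tht\le1+\delta$ a.e.\ on $D^+$ at all times. Therefore the \emph{deficit}
\[
\rho:=(1-\delta-\tht)_+
\]
satisfies $0\le\rho\le1$ and $|1-\rho-\tht|\le\delta$ on $D^+$. By \eqref{4.1},
\begin{equation}\label{4.4}
\big|u(t,x)-u[1-\rho(t,\cdot)](x)\big|\le C\delta|x|^\gamma,
\end{equation}
and $|u|\le V$ on $[0,2]^2$ for some $V$ depending only on $\alpha$.

Choose $\eps_0$ so that $\eps+VT_\eps\le h$ for $\eps\le\eps_0$, which also gives $\ell(0)\le R_0$. Using \eqref{1.5} for $\rho$, with $\phi=(\min\{x_1-\eps,2-x_1,2-x_2\}-Vt)_+$, we find that $\rho(t,\cdot)$ vanishes on $(h,\frac32)\times(0,\frac32)$. So
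\[
\tilde\rho:=\rho\,\chi_{(0,1)^2}
\]
is supported in $\{x_1\le h\}$. Inserting a cutoff shows that
\begin{equation}\label{4.5}
\frac d{dt}\int\tilde\rho\,\phi\,dx=\int\tilde\rho\,(\pa_t\phi+u\cdot\nabla\phi)\,dx
\end{equation}
holds for all locally Lipschitz $\phi$ that vanish near $[0,h]\times[1,\infty)$.

Our main quantity is the localized moment
\[
I(t,R):=\int\tilde\rho(t,x)\,x_1(R-x_2)_+\,dx.
\]
We have $I(t,R)\le\frac14h^2R^2$ and $I(0,R)\le\frac14\eps^2R^2$, so
\begin{equation}\label{4.6}
I(t,R)\le\tfrac14dR^4\qquad\text{if }R\ge R_0,\text{ or if }t=0\text{ and }R\ge\ell(0).
\end{equation}
We will show that for all $t\in[0,T]$,
\begin{equation}\label{4.7}
I(t,R)\le dR^4\qquad\text{for all }R\ge\ell(t).
\end{equation}
At any time at which \eqref{4.7} holds, we have for all positive $R\ge\ell(t)$,
\begin{equation}\label{4.8}
\int_{\{x_2<R\}}\tilde\rho\,x_1\,dx\le\frac{I(t,2R)}R\le16dR^3\qquad\text{and}\qquad\int_{\{x_2<R\}}\tilde\rho\,dx\le17\sqrt d\,R^2.
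\end{equation}
(For the second bound, split the integral at $x_1=\sqrt dR$.) Since $\tht\ge1-\delta-\rho$ and $\delta+17\sqrt d\le\frac12$, this yields \eqref{1.6}.

By \eqref{4.5}, $I$ is continuous on $[0,T]\times[0,R_0]$. In view of \eqref{4.6}, it therefore suffices to prove the following: if $t_*\le T$, $t_*<T_\eps$, and \eqref{4.7} holds on $[0,t_*]$, then
\begin{equation}\label{4.9}
I(t_*,R)\le\tfrac12dR^4\qquad\text{for all }R\in[\ell(t_*),R_0].
\end{equation}
So let us assume \eqref{4.7} on $[0,t_*]$, and only consider these times.

\bigskip\noindent
{\bf Estimating the support of the deficit.}
Let $R\in[\ell(t),R_0]$ and $Q_R:=(0,MR)^2\subseteq(0,1)^2$. Since $0\le\rho\le1$, rearrangement and \eqref{4.8} give for all $x$,
\begin{equation}\label{4.10}
\int_{Q_R}\frac{\rho(t,y)}{|x-y|^{2-\gamma}}\,dy\le C\Big(\int_{Q_R}\rho\,dy\Big)^{\gamma/2}\le C\eta R^\gamma.
\end{equation}
When $x\in(0,2R]^2$, we also have $\int_{D^+\setminus Q_R}|\mathcal K(x,y)|\,dy\le CR(MR)^{-2\alpha}\le C\eta R^\gamma$. So \eqref{4.4} yields
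\begin{equation}\label{4.11}
|u(t,x)-u^*(x)|\le C\eta R^\gamma\qquad\text{for }x\in(0,2R]^2.
\end{equation}
If $x_2+\ell(t)\le x_1\le h$, we can use this with $R=x_1$. When $\eta$ is small, \eqref{4.3} then gives
\[
u_1(t,x)-u_2(t,x)\le-x_1^\gamma\le\ell'(t).
\]
So the right-hand side of \eqref{4.5} is non-positive for $\phi=(x_1-x_2-\ell(t))_+$. The integral $\int\tilde\rho\phi\,dx$ is initially zero because $\eps\le\ell(0)$, and hence
\begin{equation}\label{4.12}
\tilde\rho(t,x)=0\qquad\text{for a.e.\ $x$ with }x_1>x_2+\ell(t).
\end{equation}

\medskip\noindent
{\bf Estimating the moments.}
Fix $s\ge0$, let $R=R(t):=\ell(t)+s$, and consider the times at which $R\le R_0$. Let $\psi(x):=(R-x_2)_+$. By \eqref{4.12}, $\tilde\rho$ vanishes on $\{x_2<R\}$ outside of $(0,2R]\times(0,R)$. From \eqref{4.5} we obtain
\begin{equation}\label{4.13}
\frac d{dt}I(t,R)=\int\tilde\rho\,\psi u_1\,dx+\int_{\{x_2<R\}}\tilde\rho\,x_1(R'-u_2)\,dx.
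\end{equation}
Since $R'\le0$ and $u_2^*\ge0$, the last integral is at most $C\eta dR^{3+\gamma}$ by \eqref{4.11} and \eqref{4.8}.

The bound \eqref{4.11} is too weak for the first integral, because $u_1^*$ vanishes on the $x_2$ axis. We use instead that $K^s(1-\rho)\ge0$. For $x\in(0,2R]\times(0,R)$, this, \eqref{4.3}, and \eqref{4.4} give
\[
u_1(t,x)\le-\tfrac12x_1R^{-2\alpha}-\int_{D^+}K^a(x,y)\rho(t,y)\,dy+C\delta R^\gamma.
\]
The first term contributes $-\frac12R^{-2\alpha}I(t,R)$ to \eqref{4.13}, and the last at most $C\delta R^{3+\gamma}\le C\eta dR^{3+\gamma}$. By \eqref{4.2}, the part of the middle term with $y\notin Q_R$ contributes at most
\[
C(MR)^{-2\alpha}I(t,R)\le C\eta dR^{3+\gamma}.
\]
For the remaining part, note that $\tilde\rho\psi=\rho\psi\chi_{Q_R}$. Antisymmetry of $K^a$ shows that its contribution is
\[
-\frac12\iint_{Q_R\times Q_R}K^a(x,y)\,(\psi(x)-\psi(y))\,\rho(t,x)\rho(t,y)\,dx\,dy.
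\]
The integrand is symmetric and vanishes unless $x_2<R$ or $y_2<R$. So by \eqref{4.2}, \eqref{4.10}, and \eqref{4.8}, this is at most
\[
C\int_{\{x_2<R\}}\tilde\rho(t,x)\,x_1\int_{Q_R}\frac{\rho(t,y)}{|x-y|^{2-\gamma}}\,dy\,dx\le C\eta dR^{3+\gamma}.
\]

Since $3+\gamma=4-2\alpha$, we have proved that
\[
\frac d{dt}I(t,R)\le R^{-2\alpha}\big(-\tfrac12I(t,R)+C\eta dR^4\big).
\]
We also have $|R'|\le\frac1{16}R^\gamma$. So if $\eta$ is small enough, then $y(t):=R(t)^{-4}I(t,R(t))$ satisfies
\[
y'\le R^{-2\alpha}\big(-\tfrac14y+C\eta d\big)\le-\tfrac14R^{-2\alpha}\big(y-\tfrac d2\big).
\]
At the first time at which $R(t)\le R_0$, either $t=0$ or $R(t)=R_0$, so $y\le\frac d4$ there by \eqref{4.6}. Hence $y(t_*)\le\frac d2$ whenever $R(t_*)\le R_0$. As $s\ge0$ was arbitrary, this is \eqref{4.9}, and the proof is finished.

\begin{thebibliography}{99}

\bibitem{BahChe}
H.~Bahouri and J.-Y.~Chemin,
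{\it \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides},
Arch. Ration. Mech. Anal. {\bf 127} (1994), 159--181.

\bibitem{BXX}
C.~Bai, L.~Xue, and Z.~Xue,
{\it Sharp existence threshold and geometry of graph-type Sadovskii patches for the generalized SQG equation},
preprint, arXiv:2612.35286.

\bibitem{ChrKis}
M.~Christ and A.~Kiselev,
{\it Maximal functions associated to filtrations},
J. Funct. Anal. {\bf 179} (2001), 409--425.

\bibitem{ConNgu}
P.~Constantin and H.Q.~Nguyen,
{\it Local and global strong solutions for SQG in bounded domains},
Phys. D {\bf 376/377} (2018), 195--203.

\bibitem{GanPat}
F.~Gancedo and N.~Patel,
{\it On the local existence and blow-up for generalized SQG patches},
Ann. PDE {\bf 7} (2021), Paper No. 4.

\bibitem{GLPS}
F.~Golse, P.-L.~Lions, B.~Perthame, and R.~Sentis,
{\it Regularity of the moments of the solution of a transport equation},
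J. Funct. Anal. {\bf 76} (1988), 110--125.

\bibitem{HKR}
D.~Han-Kwan and F.~Rousset,
{\it Quasineutral limit for Vlasov--Poisson with Penrose stable data},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 49} (2016), 1445--1495.

\bibitem{HQSW}
T.Y.~Hou, X.~Qin, Y.~Sire, and Y.~Wu,
{\it Self-similar blow-up profile for the one-dimensional reduction of generalized SQG with infinite energy},
preprint, arXiv:2603.11301.

\bibitem{ISG}
D.~Iftimie, T.C.~Sideris, and P.~Gamblin,
{\it On the evolution of compactly supported planar vorticity},
Comm. Partial Differential Equations {\bf 24} (1999), 1709--1730.

\bibitem{JeoZla}
J.~Jeon and A.~Zlato\v s,
{\it Well-posedness and finite time singularity for touching g-SQG patches on the plane},
arXiv:2509.01687.

\bibitem{JKM}
I.-J.~Jeong, J.~Kim, and H.~Miura,
{\it Wellposedness of inviscid SQG in the half-plane},
arXiv:2506.06601.

\bibitem{JKY}
I.-J.~Jeong, J.~Kim, and Y.~Yao,
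{\it On well-posedness of $\alpha$-SQG equations in the half-plane},
arXiv:2305.04300.

\bibitem{Kato}
T.~Kato,
{\it Wave operators and similarity for some non-selfadjoint operators},
Math. Ann. {\bf 162} (1966), 258--279.

\bibitem{KRYZ}
A.~Kiselev, L.~Ryzhik, Y.~Yao, and A.~Zlato\v s,
{\it Finite time singularity for the modified SQG patch equation},
Ann. of Math. (2) {\bf 184} (2016), 909--948.

\bibitem{KS}
A.~Kiselev and V.~\v Sver\'ak,
{\it Small scale creation for solutions of the incompressible two dimensional Euler equation},
Ann. of Math. (2) {\bf 180} (2014), 1205--1220.

\bibitem{KYZ}
A.~Kiselev, Y.~Yao, and A.~Zlato\v s,
{\it Local regularity for the modified SQG patch equation},
Comm. Pure Appl. Math. {\bf 70} (2017), 1253--1315.

\bibitem{MasRou}
N.~Masmoudi and F.~Rousset,
{\it Uniform regularity for the Navier--Stokes equation with Navier boundary condition},
Arch. Ration. Mech. Anal. {\bf 203} (2012), 529--575.

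\bibitem{MTXX}
Q.~Miao, C.~Tan, L.~Xue, and Z.~Xue,
{\it Local regularity and finite-time singularity for a class of generalized SQG patches on the half-plane},
arXiv:2410.19273.

\bibitem{Zla}
A.~Zlato\v s,
{\it Local regularity and finite time singularity for the generalized SQG equation on the half-plane},
arXiv:2305.02427.

\end{thebibliography}
\end{document}
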